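\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{pb}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\Ga}{\Gamma}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ol}{\overline}

\begin{document}

\title{Horocycles in degenerate 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{30F40, 37A17, 57K32}


\begin{abstract}
We prove an analog of Ratner's orbit closure theorem for hyperbolic 3-manifolds with finitely generated fundamental group and limit set the whole sphere. A horocycle based at a conical limit point is either dense in the frame bundle or parallel to a closed geodesic plane. The conical hypothesis cannot be dropped. We also show that there are only finitely many closed geodesic planes unless all traces are algebraic.
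\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In a homogeneous space of finite volume, the closure of a unipotent orbit is the orbit of a closed subgroup. This is Ratner's theorem \cite{ratner}, which followed work of Hedlund \cite{hedlund} and Margulis \cite{margulis}. In infinite volume the main test cases are hyperbolic 3-manifolds, where there are two kinds of unipotent orbits: horospheres and horocycles. Lecuire and Mj \cite{lm} proposed the study of these orbits in degenerate 3-manifolds, and took up horospheres. By a theorem of Eberlein \cite{eberlein}, a horosphere in such a manifold is dense unless its geodesic ray is almost minimizing. The non-dense ones have since been studied in cyclic covers by Farre, Landesberg and Minsky \cite{flm}.

Horocycles are harder, because a horocycle is only a part of a strong stable manifold. McMullen, Mohammadi and Oh \cite{mmo-horo} classified their closures when the convex core is compact and has totally geodesic boundary. This was extended to higher dimensions by Lee and Oh \cite{lee-oh}, and to manifolds with rank two cusps by Kim and Lee \cite{kim-lee}. All these manifolds are geometrically finite. Beyond that class, the results known to us concern generic horocycles \cite{ms}. In this paper we determine the closures of individual horocycles in every degenerate manifold, with no restriction on the topology, the cusps or the geometry of the ends.

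Let $G=\PSL_2(\C)$ and $H=\PSL_2(\R)$. Let $U$, $V$ and $A$ be the groups of maps
$$u_t:\zeta\mapsto\zeta+t,\qquad v_t:\zeta\mapsto\zeta+it,\qquad a_r:\zeta\mapsto r\zeta\qquad(t\in\R,\ r>0).$$
The frame bundle of $M=\Ga\backslash\bH^3$ is $X=\Ga\backslash G$. Orbits of $U$, $A$ and $H$ project to horocycles, geodesics and geodesic planes. A frame $x=\Ga g$ is {\bf exiting} if $xa_r$ leaves every compact set as $r\to\infty$. Thus $x$ is non-exiting exactly when the base point $g(\infty)$ of its horocycle is a conical limit point.

\medskip

\noindent{\bf Convention:} Throughout, $\Ga<G$ is a finitely generated, torsion-free, discrete group whose limit set is the whole sphere. Parabolics are allowed.

\begin{theorem}\label{main}
Let $x\in X$ be non-exiting. Then one of the following holds.
\begin{enumerate}
\item $xU$ is dense in $X$.
\item $\ol{xU}=Yv$ for some closed $H$-orbit $Y$ and some $v\in V$.
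\end{enumerate}
\end{theorem}

In the second case $\ol{xU}$ is a closed orbit of $v^{-1}Hv$, and it projects to a surface equidistant from a closed geodesic plane. In both cases the closure is {\bf homogeneous}, that is, an orbit of a closed connected subgroup containing $U$.

The proof also describes closed invariant sets, and gives a counterpart of Eberlein's criterion which holds for all frames, exiting or not.

\begin{theorem}\label{omni}
\mbox{}
\begin{enumerate}
\item A closed $U$-invariant set $Z\neq X$ is the union of a set of exiting frames and finitely many sets $Y_jV_j$, where $Y_j$ is a closed $H$-orbit and $V_j\subset V$ is compact.
\item For any $x\in X$, the orbit $xU$ is dense if and only if, as $r\to\infty$, the sets $xUa_r$ accumulate at some frame whose $H$-orbit is not closed.
\item A closed $AU$-invariant set $Z\neq X$ is a finite union of closed $H$-orbits.
\end{enumerate}
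\end{theorem}

Item (3) is a step towards the other statements. It implies that every geodesic plane in $M$ is closed or dense. The closest earlier result is that of Mj \cite{mj-planes}, for degenerate manifolds with incompressible core: a {\it minimal} closed $H$-invariant set is a closed orbit or the whole space. For planes in acylindrical convex cocompact manifolds see \cite{mmo-planes, mmo-core}.

The second alternative of Theorem \ref{main} raises the next problem.

\begin{pb}
How many closed geodesic planes does $M$ contain?
\end{pb}

In finite volume, infinitely many closed planes force arithmeticity \cite{bfms, mm}. Miller \cite{miller} has proved an analog for convex cocompact manifolds with Fuchsian ends. In those settings the traces are algebraic from the outset, whereas degenerate manifolds come in uncountable families. For degenerate manifolds without cusps, finiteness of the number of {\it compact} geodesic surfaces is shown in \cite{mj-planes}. A closed plane, however, may have infinite area.

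\begin{theorem}\label{finite}
If $M$ contains infinitely many closed geodesic planes, then every element of $\Ga$ has algebraic trace. In particular, this happens for only countably many $M$ up to isometry.
\end{theorem}

Some exception is needed, as covers of arithmetic manifolds containing a geodesic surface show. We do not know whether these are the only exceptions.

\begin{pb}\label{pb-exit}
Does Theorem \ref{main} hold for exiting frames?
\end{pb}

The answer depends on how fast the geodesic exits.

\begin{theorem}\label{exit}
Let $M$ be the cover corresponding to the fiber of a closed fibered hyperbolic 3-manifold.
\begin{enumerate}
\item There is $\epsilon>0$ such that the conclusion of Theorem \ref{main} holds whenever the unit speed ray $\alpha$ of $x$ satisfies $\liminf_{t\to\infty}d_M(\alpha(0),\alpha(t))/t<\epsilon$.
\item There is a frame $x$ with a minimizing ray such that $\ol{xU}$ is not homogeneous.
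\end{enumerate}
\end{theorem}

So Ratner's theorem, stated without restriction, is false for degenerate manifolds. We do not classify the non-homogeneous closures.

We now describe the proofs. Polynomial divergence of nearby horocycles can be used only if a horocycle returns to a compact set at the scale where the divergence is visible. In \cite{mmo-planes, mmo-horo} such returns come from the compact convex core. Here the convex core is all of $M$, and a conical point gives information only at a sparse sequence of scales. Our main geometric result, Theorem \ref{half}, says that one compact set meets every geodesic half-plane. Its proof shows that a half-plane avoiding that set would contain a uniformly embedded binary tree, and this would make Brownian motion on $M$ transient. No model of the ends is needed.

Section \ref{dense} uses Margulis' method of minimal sets, with the thick sets of return times introduced in \cite{mmo-planes, mmo-core}. As in \cite{mmo-horo}, we first find a closed plane in the closure and then study how the horocycle leaves it. The outcome, Theorem \ref{arcs}, is a statement about finite arcs in the spirit of Dani and Margulis \cite{dm}. Theorem \ref{finite} is proved in Section \ref{traces} by a maximum principle for derivations of the field $\R$. Section \ref{examples} deals with Problem \ref{pb-exit}.

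\section{Half-planes and recurrence}

\subsection{Notation and known results}
We write $\bH^3=\{(z,r):z\in\C,\ r>0\}$, $o=(0,1)$ and $\Pi=\{(s,r):s\in\R,\ r>0\}$. Then $u_sa_ro=(s,r)$ and $a_ru_s=u_{rs}a_r$. Put $N=UV$ and $B=AU$; the latter is the stabilizer of $\infty$ in $H$. The property of being exiting is invariant under $AN$. We give $X$ the metric induced by a left invariant Riemannian metric on $G$. Since $\Ga$ preserves no circle, it is Zariski dense in $G$ viewed as a real algebraic group.

We shall use two known results. The first is due to Canary \cite{canary}, following Thurston and Bonahon, and applies to $M$ by the Tameness Theorem \cite{agol, cg}. For the equivalence of its two forms see \cite{grigoryan}.

\begin{theorem}\label{recurrent}
Every positive superharmonic function on $M$ is constant. Equivalently, for every compact set in $M$ there are functions $\varphi\in C_c^\infty(M)$ equal to $1$ on that set with $\int_M|\nabla\varphi|^2$ arbitrarily small.
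\end{theorem}

\begin{theorem}\label{horo}
\mbox{}
\begin{enumerate}
\item \cite{hedlund, eberlein} Let $\Delta<H$ be discrete and torsion-free, with limit set the whole circle. Then every non-exiting point of $\Delta\backslash H$ has a dense $U$-orbit.
\item \cite{ferte, lo} Every non-exiting point of $X$ has a dense $N$-orbit.
\end{enumerate}
\end{theorem}

The letter $w$ will denote a real polynomial of degree at most two, and $\exp(iw)\in G$ the time one map of the vector field $iw(\zeta)\,d/d\zeta$. Thus $\exp(i\sigma)=v_\sigma$ for a constant $\sigma$, and
\begin{equation}\label{conj}
(u_ta_r)^{-1}\exp(iw)\,u_ta_r=\exp\big(i\,w(t+r\,\cdot\,)/r\big).
\end{equation}
Both $(h,w)\mapsto h\exp(iw)$ and $(h,w)\mapsto\exp(iw)h$, with $h\in H$, give coordinates on $G$ near the identity $e$.

Two facts about a polynomial of degree at most two, with maximum modulus $m$ on $[-r,r]$, will be used often. Its first and second derivatives on that interval are $O(m/r)$ and $O(m/r^2)$. Also, given three points of $[-r,r]$ at mutual distance at least $c_1r$, its modulus at one of them is at least $c_2m$, where $c_2>0$ depends only on $c_1$. We refer to the second fact as {\bf interpolation}.

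\subsection{A compact set meeting every half-plane}

\begin{theorem}\label{half}
There is a compact set $K\subset M$ which meets the image of every geodesic half-plane of $\bH^3$.
\end{theorem}

The proof occupies this subsection. Let $\GG\subset\bH^3$ be the image of the Cayley graph of $\Ga$, for a finite generating set, under an equivariant map with geodesic edges. It is connected, has compact quotient, and accumulates at every point of the sphere. Two distinct closed half-planes with a common boundary line cut $\bH^3$ into two parts, each with an open set of ideal points. Hence:
\begin{equation}\label{wedge}
\text{$\GG$ meets the union of any two such half-planes.}
\end{equation}
In particular $\GG$ meets every plane.

Let $K$ be the image in $M$ of the closed $1$-neighborhood of $\GG$, and suppose that some half-plane misses this neighborhood. Its ideal arc has an interior point fixed by no nontrivial element of $\Ga$. After conjugating, we may assume that this point is $0$ and that the half-plane is $D_1$, where
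$$D_\rho=\{(s,r)\in\Pi:s^2+r^2\le\rho^2\}.$$

\begin{claim}\label{proper}
If $q_n\in\Pi$ converges to a point of $(-1,1)$, then $d(q_n,\Ga o)\to\infty$. In particular, $D_\rho$ maps properly to $M$ for $\rho<1$.
\end{claim}

\begin{proof}
Otherwise, along a subsequence, $\gamma_nq_n$ is bounded for some $\gamma_n\in\Ga$. The half-plane $D_1$ contains discs about $q_n$ whose radii tend to infinity. So a subsequence of $\gamma_nD_1$ converges to a complete plane at distance at least $1$ from $\GG$, contradicting \eqref{wedge}.
\end{proof}

\begin{claim}\label{disjoint}
There is $\rho\in(0,1)$ such that the set $\Sigma=\{\gamma\in\Ga\setminus\{e\}:d(\gamma D_\rho,D_\rho)<1\}$ has the following property. The planes $\gamma\Pi$, $\gamma\in\Sigma$, are disjoint from $\Pi$, and their intersections with the $1$-neighborhood of $\Pi$ form a locally finite family of pairwise disjoint sets.
\end{claim}

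\begin{proof}
Let $q_n,q_n'\in\Pi$ tend to $0$, and let $\gamma_n\ne e$ satisfy $d(\gamma_nq_n,q_n')<1$. No element occurs infinitely often among the $\gamma_n$, since it would fix $0$.

We first show that $\gamma_n^{-1}o\to0$. If not, then along a subsequence the segments $[\gamma_n^{-1}o,q_n]$ pass within bounded distance of $o$. Applying $\gamma_n$, we find that $\gamma_no$ is within bounded distance of a point $q_n''\in[o,q_n']\subset\Pi$. As $\gamma_no$ leaves every compact set, $q_n''\to0$. This contradicts Claim \ref{proper}.

By Claim \ref{proper} again, $d(o,\gamma_n\Pi)=d(\gamma_n^{-1}o,\Pi)\to\infty$. Since $\gamma_n\Pi$ contains $\gamma_nq_n\to0$, the planes $\gamma_n\Pi$ shrink to the ideal point $0$. By symmetry, so do the planes $\gamma_n^{-1}\Pi$. Suppose that $n$ is large and $\gamma_n\Pi$ meets $\Pi$, necessarily in a line $\ell$. Both $\ell$ and $\gamma_n^{-1}\ell$ are lines of $\Pi$ close to $0$, so each bounds a half-plane inside $D_1$. Then $D_1\cup\gamma_nD_1$ contains two distinct half-planes bounded by $\ell$, contradicting \eqref{wedge}.

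It follows that there is $\rho_1<1$ such that $\gamma\Pi\cap\Pi=\emptyset$ whenever $\gamma\neq e$ and $d(\gamma D_{\rho_1},D_{\rho_1})<1$. In particular the translates of $D_{\rho_1}$ are pairwise disjoint. They are locally finite by Claim \ref{proper}. It also follows that, for small $\rho<\rho_1$ and all $\gamma\in\Sigma$, the points of $\Pi$ within distance $1$ of $\gamma^{-1}\Pi$ lie in $D_{\rho_1}$. Equivalently, the points of $\gamma\Pi$ within distance $1$ of $\Pi$ lie in $\gamma D_{\rho_1}$.
\end{proof}

Next we find a tree in $D_\rho$ that keeps away from these planes. The underlying idea, that disjoint planes are close on only a small part of their area, is familiar from collar theorems such as \cite{basmajian}.

For $\gamma\in\Sigma$, the plane $\gamma\Pi$ has an equation
$$\pm\im z=k_2(|z|^2+r^2)+k_1\re z+k_0$$
whose right side is positive on $\Pi$. The sign records the side of $\Pi$ on which $\gamma\Pi$ lies. The polynomial $w(s)=k_2s^2+k_1s+k_0$ is nonnegative. Define a positive function on $\Pi$ by
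$$f_\gamma(s,r)=\big(w(s)+k_2r^2\big)/r.$$
The normal geodesic to $\Pi$ at $(s,r)$ is $t\mapsto(s+ir\tanh t,\ r/\cosh t)$, so it meets $\gamma\Pi$ exactly when $\pm\tanh t=f_\gamma(s,r)$. Completing the square writes $f_\gamma$ as a nonnegative combination of $1/r$ and $((s-s_0)^2+r^2)/r$. These are exponentials of Busemann functions, so $\log f_\gamma$ is $1$-Lipschitz.

Given $\delta>0$, call $q\in\Pi$ {\bf clear} if $f_\gamma(q)\ge\delta$ for all $\gamma\in\Sigma$. If $d(q,\gamma\Pi)=t<1$, projecting the nearest point of $\gamma\Pi$ to $\Pi$ gives $f_\gamma(q)\le e^t\tanh t\le3t$. So a clear point is at distance at least $\min(1,\delta/3)$ from all these planes. By local finiteness, $q_0=(0,\rho/10)$ is clear for all small $\delta$.

Given $\lambda\le1/10$, the {\bf children} of $(s,r)$ are the points $(s+jr,\lambda r)$, $j=0,1,2,3$.

\begin{claim}
If $\lambda$ is small, and $\delta$ is small in terms of $\lambda$, then every clear point has at least two clear children.
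\end{claim}

\begin{proof}
Change coordinates by an element of $B$ so that the point is $(0,1)$. If three children are not clear, then two of them, $q$ and $q'$, satisfy $f_\gamma(q)<\delta$ and $f_{\gamma'}(q')<\delta$ with $\gamma\Pi$ and $\gamma'\Pi$ on the same side of $\Pi$. The length of $[q,q']$ is bounded in terms of $\lambda$. So for small $\delta$, both functions are less than $\tanh1$ on $[q,q']$. By Claim \ref{disjoint}, either $\gamma=\gamma'$ or $f_\gamma-f_{\gamma'}$ has no zero on this segment. Hence one of the functions, say $f_\gamma$, is less than $\delta$ at both $q$ and $q'$.

The corresponding polynomial $w$ is convex, so $0\le w\le\lambda\delta$ on a unit subinterval of $[0,3]$. Its coefficients are therefore $O(\lambda\delta)$, with an absolute constant. For small $\lambda$ this gives $f_\gamma(0,1)=k_0+k_2<\delta$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{half}]
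Start from $q_0$ and choose two clear children at each step. We get a rooted binary tree whose vertex set $T$ lies in $D_\rho$. Adjacent vertices are at bounded distance. Different generations have heights in ratio at least $10$, and two vertices of the same height $r$ are at Euclidean distance at least $r$. So $T$ is uniformly separated. Since the vertices are clear, the whole family $(\gamma q)_{\gamma\in\Ga,\,q\in T}$ is uniformly separated. Consequently, for each $R$, the disjoint union of the balls of radius $R$ about the vertices maps to $M$ with bounded multiplicity.

Let $\varphi\in C_c^\infty(M)$ be equal to $1$ on the image of the unit ball about $q_0$. Let $\varphi_q$ be the mean of its lift over the unit ball about $q\in T$. Only finitely many $\varphi_q$ are nonzero. For an edge $\mathsf e=qq'$ put $\Delta_{\mathsf e}=|\varphi_q-\varphi_{q'}|$. The Poincar\'e inequality on balls of a fixed large radius, together with bounded multiplicity, gives
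$$\sum_{\mathsf e}\Delta_{\mathsf e}^2\le C\int_M|\nabla\varphi|^2$$
with $C$ independent of $\varphi$. On the other hand, the $\Delta_{\mathsf e}$ add up to at least $1$ along every ray from the root. Let $E_n$ be the set of $2^n$ edges of generation $n$. Averaging over rays and applying Cauchy--Schwarz, we get
$$1\le\sum_{n\ge1}2^{-n}\sum_{\mathsf e\in E_n}\Delta_{\mathsf e}\le\Big(\sum_{\mathsf e}\Delta_{\mathsf e}^2\Big)^{1/2}.$$
This contradicts Theorem \ref{recurrent}.
\end{proof}

\subsection{Returns at all scales}
Let $\Omega\subset X$ be the compact set of frames over the closed $1$-neighborhood of $K$.

\begin{lemma}\label{steer}
Given a compact set $Q\subset X$, an open interval $I$ and $\epsilon>0$, there is $\eta>0$ such that every $x\in Q$ satisfies $xu_sa_r\in\Omega$ for some $s\in I$ and $r\in[\eta,\epsilon]$.
\end{lemma}

\begin{proof}
The region $I\times(0,\epsilon)\subset\Pi$ contains a half-plane. By Theorem \ref{half}, each $x$ therefore has such a pair $(s,r)$ with $xu_sa_r$ in the interior of $\Omega$. The same pair works near $x$, and $Q$ is compact.
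\end{proof}

Fix $\eta_0$ which works in Lemma \ref{steer} for $Q=\Omega$, $\epsilon=1/10$ and both intervals $(0,1/10)$ and $(8/10,9/10)$. Put
$$c=\eta_0/2,\qquad\Omega_1=\Omega\cdot\{u_sa_r:0\le s\le1,\ 1\le r\le1/\eta_0\}.$$
The following is a version of the globally thick sets of \cite{mmo-core}.

\begin{defn}
Let $0<R\le\infty$. A set $F\subset X$ is {\bf $R$-returning} if for all $x\in F$ and $0<r<R$ we have $xa_r\in\Omega_1$, and $xu_t\in F$ for some $t$ with $cr\le|t|\le r$. We write $W_R$ for the union of all $R$-returning sets, and $W=W_\infty$.
\end{defn}

Unions and closures of $R$-returning sets are $R$-returning, and so are their intersections with $U$-invariant sets. We have $W_Ra_{1/r}=W_{Rr}$, so $W$ is compact and $A$-invariant. The limit points of all sequences $x_n\in W_{R_n}$ with $R_n\to\infty$ form an $\infty$-returning set. Hence:
\begin{equation}\label{limit}
\text{if $x_n\in W_{R_n}$ and $R_n\to\infty$, then $x_n$ subconverges to a point of $W$.}
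\end{equation}

Let $F$ be $\infty$-returning and $x\in F$. Applying the definition at the scales $(c/2)^kr$, $0\le k\le3$, gives a constant $c_1>0$ such that for every $r>0$,
\begin{equation}\label{four}
\text{$xu_t\in F$ for four times $t\in[-r,r]$ at mutual distance at least $c_1r$.}
\end{equation}

\begin{lemma}\label{return}
Given a compact set $Q\subset X$ and an open interval $I$, there is $\eta>0$ with the following property. If $xa_r\in Q$, then $xu_t\in W_{\eta r}$ for some $t\in rI$.
\end{lemma}

\begin{proof}
First let $x\in\Omega$. There are $b_0,b_1\in B$, with dilation factors at least $\eta_0$, such that $xb_0,xb_1\in\Omega$, $b_0[0,1]\subset[0,1/5]$ and $b_1[0,1]\subset[4/5,1]$. Repeat the choice at $xb_0$ and $xb_1$, and so on. We obtain nested intervals $b[0,1]$ with $xb\in\Omega$, which define a Cantor set $T\subset[0,1]$.

Given $t\in T$ and $r<1$, take the first of these intervals which contains $t$ and has length $l\le r$. Then $l\ge\eta_0r$, so $xu_ta_r=xb\cdot b^{-1}u_ta_r\in\Omega_1$. Any point $t'\in T$ in the child interval not containing $t$ satisfies $cr\le|t-t'|\le r$. So $\{xu_t:t\in T\}$ is $1$-returning.

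For $x\in Q$, Lemma \ref{steer} gives $xu_sa_l\in\Omega$ with $[s,s+l]\subset I$ and $l\ge\eta$. By the first case, $xu_{s+lt}\in W_l\subset W_\eta$ for some $t\in[0,1]$. This proves the lemma for $r=1$. The general case follows on multiplying by $a_{1/r}$.
\end{proof}

\begin{cor}\label{meets}
Every nonempty closed $B$-invariant set meets $W$. So does every closed $U$-invariant set containing a non-exiting frame.
\end{cor}

\begin{proof}
In both cases the set contains frames $x_n$ with $x_na_{r_n}$ bounded and $r_n\to\infty$. Apply Lemma \ref{return} and \eqref{limit}.
\end{proof}

\section{Dense and non-dense horocycles}\label{dense}

In this section we pass to subsequences without changing notation. We begin with three ways of recognizing that an invariant set is all of $X$.

\begin{lemma}\label{all}
A closed $U$-invariant set $Z$ equals $X$ in each of the following cases.
\begin{enumerate}
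\item For some $x\in W$, it contains $xv_s$ for all $s\ge0$, or for all $s\le0$.
\item It is $B$-invariant and contains $xv_s$ for some $x\in X$ and all $s$ in an open interval.
\item It contains sets $Y_nv_{\tau_n}$, where the $Y_n$ are closed $H$-orbits and $|\tau_n|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{horo}(2) it is enough to find $z\in W$ with $zV\subset Z$.

(1) Assume $s\ge0$. The frames $xv_na_n=xa_nv_1$ are bounded. By Lemma \ref{return} there are $z_n\in xv_nU\cap W_{\eta n}$, and $z_nv_s\in Z$ for $|s|\le n$. Take $z=\lim z_n$.

(2) We may assume that the interval is $(-\epsilon,\epsilon)$. Choose $xu_t\in W_\eta$ and put $z_n=xu_ta_{1/n}\in W_{\eta n}$. Then $z_nv_s\in Z$ for $|s|<\epsilon n$. Take $z=\lim z_n$.

(3) By Corollary \ref{meets}, applied first to $Y_n$ and then to $Y_nv_{\tau_n}$, there is $z_n\in Y_nv_{\tau_n}\cap W$. The set $Y_nv_{\tau_n}$ is invariant under the maps
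$$v_{-\tau_n}a_rv_{\tau_n}:\zeta\mapsto r\zeta+i\tau_n(r-1).$$
For $r=1+s/\tau_n$ these converge to $v_s$. Again take $z=\lim z_n$.
\end{proof}

\subsection{Minimal sets}
The next proposition is Margulis' argument in the relative form of \cite{mmo-planes}. We include the proof because we need it for an arbitrary returning set. A {\bf half} of a one-parameter group is the image of $[0,\infty)$ or of $(-\infty,0]$.

\begin{prop}\label{minimal}
Let $F$ be a nonempty compact $\infty$-returning set, contained in a closed $U$-invariant set $Z$. Then $Z$ has a closed $U$-invariant subset $Z_0$ meeting $F$ such that:
\begin{enumerate}
\item $\ol{xpU}=Z_0p$ for all $x\in Z_0\cap F$ and $p\in AN$;
\item $Z_0S\subset Z_0$, where $S$ is a half of $V$ or a half of $vAv^{-1}$ for some $v\in V$.
\end{enumerate}
\end{prop}

\begin{proof}
By Zorn's lemma, choose $Z_0$ minimal among the closed $U$-invariant subsets of $Z$ that meet $F$. Since $AN$ normalizes $U$, (1) holds. For (2), it suffices to show that the closed semigroup $S_0=\{p\in AV:Z_0p\subset Z_0\}$ has nontrivial elements arbitrarily near $e$. Indeed, limits of their powers then give a half of a one-parameter subgroup of $AV$, and these subgroups are $V$ and the conjugates $vAv^{-1}$.

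Take $x_0\in Z_0\cap F$ and return times $|s_n|\to\infty$ with $x_0u_{s_n}\to x\in Z_0\cap F$. Write $x_0u_{s_n}=xg_n$ with $g_n\to e$. The orbit $x_0U$ is not periodic, since $x_0A$ is bounded. So we may assume that $g_n\notin U$. If $g_n\in AN$ infinitely often, then by (1) the $AV$-components of the $g_n$ are the required elements.

Otherwise write $g_n=\left(\begin{smallmatrix}\alpha_n&\beta_n\\ \kappa_n&\nu_n\end{smallmatrix}\right)$, close to the identity matrix, and put
$$p_n(t)=\alpha_n-t\kappa_n,\qquad q_n(t)=\im\big(\ol{p_n(t)}\,(\beta_n-t\nu_n)\big).$$
When $p_n(t)\neq0$, the coset $u_{-t}g_nU$ contains a matrix
$$k_n(t)=\begin{pmatrix}p_n(t)&iq_n(t)/\ol{p_n(t)}\\ \kappa_n&*\end{pmatrix}.$$
The polynomial map $(p_n-1,q_n)$ has degree at most two and its coefficients tend to $0$. It is not constant, because $g_n\notin AN$. Fix a small $\epsilon>0$, and choose $r_n\to\infty$ so that its maximum norm on $[-r_n,r_n]$ is $\epsilon$. By \eqref{four} and interpolation, there is $t_n\in[-r_n,r_n]$ with $xu_{t_n}\in F$ at which the norm is at least $c_2\epsilon$.

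The leading coefficients satisfy $\kappa_n=O(1/r_n)$ and $\im(\ol{\kappa_n}\nu_n)=O(1/r_n^2)$. As $\nu_n\to1$, we get $\im(t_n\kappa_n)\to0$, so $\im p_n(t_n)\to0$. Hence $k_n(t_n)$ converges to some $p\in AV\setminus\{e\}$ at distance $O(\epsilon)$ from $e$. Now $xu_{t_n}k_n(t_n)\in Z_0$ and $xu_{t_n}\to x'\in Z_0\cap F$. So $x'p\in Z_0$, and $p\in S_0$ by (1).
\end{proof}

\subsection{Sets invariant under the affine group}

\begin{lemma}\label{closed}
Let $Y$ be a closed $H$-orbit. Then every $B$-orbit in $Y$ is dense in $Y$. If $v\in V$ and $x\in Yv$ is non-exiting, then $\ol{xU}=Yv$.
\end{lemma}

\begin{proof}
The orbit map identifies $Y=\Ga gH$ homeomorphically with $\Delta\backslash H$, where $\Delta=g^{-1}\Ga g\cap H$. Since $Y\cap\Omega$ is compact, Theorem \ref{half} shows that every half-plane of $\Pi$ comes within a fixed distance of $\Delta o$. So the limit set of $\Delta$ is the whole circle $H/B$. Minimality of the action on the limit set gives the first statement. Theorem \ref{horo}(1), applied to $xv^{-1}$, gives the second.
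\end{proof}

\begin{theorem}\label{affine}
A closed $B$-invariant set $Z\ne X$ is a finite union of closed $H$-orbits.
\end{theorem}

\begin{proof}
Let $Z'$ be the set of $x\in Z$ such that $xg_n\in Z$ for some sequence $g_n\to e$ in $G\setminus H$. It is closed and $B$-invariant. We first show that it is empty.

Suppose not. By Corollary \ref{meets} we may apply Proposition \ref{minimal} to $Z'$ and $F=Z'\cap W$, obtaining $Z_0$ and $S$. Take $x\in Z_0\cap W$ and $xg_n\in Z$, where $g_n=\exp(iw_n)h_n\to e$ and $w_n\ne0$. By \eqref{conj}, for all $t$,
\begin{equation}\label{shear}
xu_t\,\exp\big(iw_n(t+\cdot\,)\big)\,u_{-t}h_nB\subset Z.
\end{equation}
The coset $u_{-t}h_nB$ contains an element close to $e$ when $|h_n(\infty)-t|$ is large or infinite.

We claim that $x'v_\sigma\in Z$ for some $x'\in Z_0\cap W$ and $\sigma\ne0$. If some $w_n$ is constant, fix that $n$ and let $|t|\to\infty$ in \eqref{shear} through times with $xu_t\in W$. Otherwise, choose $r_n\to\infty$ so that the maximum of $|w_n|$ on $[-r_n,r_n]$ is $1$. Take the four times given by \eqref{four} and discard one nearest to $h_n(\infty)$. By interpolation, one of the remaining times $t_n$ has $|w_n(t_n)|\ge c_2$. Moreover $|h_n(\infty)-t_n|\ge c_1r_n/2$, and $w_n(t_n+\cdot\,)$ converges to a nonzero constant $\sigma$. Passing to the limit in \eqref{shear} proves the claim.

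Thus $Z_0v_\sigma\subset Z$, and $Z$ contains both $xSA$ and $xSv_\sigma A$. For $p\in AV$, the coset $pA$ contains the translation by $p(0)$. At least one of the points $0$ and $i\sigma$ is moved by $S$ through a nontrivial interval of $i\R$. So Lemma \ref{all}(2) gives $Z=X$, a contradiction.

Hence $Z'=\emptyset$. So $Z$ is locally contained in a single $H$-orbit, and $ZH$ is a countable union of $H$-orbits. In particular $ZH\ne X$. Also $ZH=Z\cdot{\rm PSO}(2)$ is closed. Applying the first part to $ZH$, we see that each $H$-orbit in $ZH$ is relatively open, and therefore closed. All these orbits meet the compact set $\Omega$, so there are finitely many. Finally $Z=ZH$ by Lemma \ref{closed}.
\end{proof}

\subsection{Horocycles near a closed plane}
The next lemma says that a non-dense horocycle which comes close to a closed plane stays at bounded distance from it, up to the scale at which its geodesic leaves a given compact set.

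\begin{lemma}\label{near}
Let $\OO\subset X$ be open and nonempty, $Q\subset X$ compact, $Y$ a closed $H$-orbit and $v\in V$. Let $R_n\in[1,\infty]$ tend to $\infty$, and let $z_n$ converge to a point of $Yv$. Assume that
$$z_na_r\in Q\ \text{ for }1\le r<R_n,\qquad z_nu_t\notin\OO\ \text{ for }|t|<R_n.$$
Write $z_n=y_n\exp(iw_n)v$ with $y_n\in Y$ and $w_n\to0$. Then
$$\limsup_{n\to\infty}\ \sup_{|t|<R_n}|w_n(t)|<\infty.$$
In particular, if all $R_n=\infty$, then $z_n\in YV$ for large $n$.
\end{lemma}

\begin{proof}
Suppose that the suprema tend to infinity, and fix $m\ge1$. For large $n$ there is $r_n<R_n$ such that the maximum of $|w_n|$ on $[-r_n,r_n]$ is $m$. As $w_n\to0$, we have $r_n\to\infty$.

Apply Lemma \ref{return} at scale $r_n$ to three fixed intervals with disjoint closures in $[-1/2,1/2]$. By interpolation we obtain $|t_n|\le r_n/2$ with $z_nu_{t_n}\in W_{\eta r_n}$ and $|w_n(t_n)|\ge c_3m$, where $c_3>0$ is absolute. We have
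$$z_nu_{t_n}=y_nu_{t_n}\exp\big(iw_n(t_n+\cdot\,)\big)\,v.$$
These frames converge to some $z'\in W\cap Yv_\sigma v$ with $|\sigma|\ge c_3m$.

The frame $z'$ lies in the closed $U$-invariant set $Z=\{x:xU\cap\OO=\emptyset\}$. By Lemma \ref{closed}, $Yv_\sigma v\subset Z$. Since $m$ is arbitrary, Lemma \ref{all}(3) gives $Z=X$, which is absurd.
\end{proof}

\begin{prop}\label{bounded}
If $x\in W$ and $xU$ is not dense, then $x\in YV$ for some closed $H$-orbit $Y$.
\end{prop}

\begin{proof}
Apply Proposition \ref{minimal} to $Z=\ol{xU}$ and $F=\ol{xU\cap W}$, and take $y\in Z_0\cap F$. By Lemma \ref{all}(1), $S$ is not a half of $V$. So $S=vA'v^{-1}$, where $A'$ is a half of $A$, and $yvUA'\subset Zv$.

By Lemma \ref{return} there is $y'\in yvU\cap W_\eta$. The orbit $y'A$ is bounded: $y'a_r$ lies in $\Omega_1$ for $r<\eta$, and is asymptotic to $ya_r\in W$ as $r\to\infty$. Choose $a_{r_n}$ tending to infinity in $A'$ with $y'a_{r_n}\to z$. Then $zA\subset Zv$, and hence $\ol{zB}\subset Zv\neq X$. By Theorem \ref{affine}, $Y=zH$ is closed.

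We now use Lemma \ref{near} twice, with $R_n=\infty$. Applied to $y'a_{r_n}$ and $\OO=X\setminus Zv$, it gives $y'a_{r_n}\in YV$ for large $n$. The set $YV$ is $AN$-invariant, so $y\in YV$. By the choice of $F$, the frame $y$ is a limit of frames $z_n\in xU\cap W$. Applied to these and $\OO=X\setminus Z$, the lemma gives $z_n\in YV$ for large $n$. Hence $x\in YV$.
\end{proof}

\subsection{Long arcs and the classification}
We can now treat arcs about which we have information at one scale only.

\begin{theorem}\label{arcs}
Let $x_n\in X$ and $R_n\to\infty$ be such that $x_na_{R_n}$ is bounded. Suppose that the arcs $\{x_nu_t:|t|\le R_n\}$ all miss a nonempty open set $\OO$. Then there is a closed $H$-orbit $Y$ such that, along a subsequence,
$$d(x_na_{R_n},Y)=O(1/R_n).$$
Moreover $x_n\in Y\exp(iw_n)$, where the $w_n$ are uniformly bounded on $[-R_n,R_n]$.
\end{theorem}

\begin{proof}
By Lemma \ref{return} there are $|t_n|<R_n/2$ with $z_n=x_nu_{t_n}\in W_{\eta R_n}$. The frames $z_na_r$, $1\le r\le R_n$, stay in a fixed compact set. Indeed, they lie in $\Omega_1$ for $r<\eta R_n$, and at bounded distance from $x_na_{R_n}$ otherwise. Also $z_nu_t\notin\OO$ for $|t|\le R_n/2$.

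By \eqref{limit}, $z_n\to z\in W$, and $zU$ misses $\OO$. By Proposition \ref{bounded}, $z\in Yv_\sigma$ for some closed $H$-orbit $Y$. Lemma \ref{near} gives $z_n\in Y\exp(i\tilde w_n)v_\sigma$, with $\tilde w_n$ uniformly bounded on $[-R_n/2,R_n/2]$. By \eqref{conj},
$$z_na_{R_n}\in Y\exp\big(i\tilde w_n(R_n\,\cdot\,)/R_n\big)\,v_{\sigma/R_n}.$$
So $z_na_{R_n}$ is within $O(1/R_n)$ of $Y$. The same holds for $x_na_{R_n}$, which differs from it by a bounded element of $U$. Thus $x_na_{R_n}\in Y\exp(i\hat w_n)$, where the coefficients of $\hat w_n$ are $O(1/R_n)$. Take $w_n=R_n\hat w_n(\,\cdot\,/R_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $R_n\to\infty$ with $xa_{R_n}$ bounded. If $xU$ is not dense, apply Theorem \ref{arcs} with $x_n=x$. The polynomials $w_n$ subconverge to a constant $\sigma$. Since $Y$ is closed, $x\in Yv_\sigma$. Lemma \ref{closed} gives $\ol{xU}=Yv_\sigma$.
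\end{proof}

\begin{proof}[Proof of Theorem \ref{omni}]
Item (3) is Theorem \ref{affine}.

(1) By Theorem \ref{main}, each non-exiting frame of $Z$ lies in a set $Yv\subset Z$ with $Y$ a closed $H$-orbit. By Lemma \ref{all}(3), the elements $v$ that occur form a bounded set. For fixed $Y$ they form a closed set. Suppose that $Y_nv_{\tau_n}\subset Z$ with the $Y_n$ distinct and $\tau_n$ convergent. By Theorem \ref{affine}, $\bigcup_{n\ge k}Y_n$ is dense for every $k$. This forces $Z=X$. So only finitely many $Y$ occur.

(2) If $xU$ is dense, then so is each $xUa_r$. These sets then accumulate at $x$, whose $H$-orbit is dense and so not closed. If $xU$ is not dense and $xu_{t_n}a_{R_n}\to x'$ with $R_n\to\infty$, then Theorem \ref{arcs}, applied to $x_n=xu_{t_n}$, puts $x'$ on a closed $H$-orbit.
\end{proof}

\section{Closed planes and traces}\label{traces}

Let $\partial:\R\to\R$ be a field derivation, that is, an additive map satisfying the Leibniz rule. We extend it to $\C$ by $\partial i=0$, and apply it to matrices entry by entry. It commutes with complex conjugation. Every real transcendental number has nonzero image under some derivation. So a complex number killed by all such $\partial$ is algebraic.

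The group $G$ acts on Hermitian $2\times2$ matrices by $g\cdot J=gJg^*$, preserving the quadratic form $\det$. The matrix $J_0=\left(\begin{smallmatrix}0&i\\-i&0\end{smallmatrix}\right)$ has stabilizer $H$, and $J_0^\perp$ is the space of real symmetric matrices. We identify the space $G/H$ of oriented planes with $\mathcal C=\{J:\det J=-1\}$. Let $\mathcal C_0\subset\mathcal C$ correspond to the closed $H$-orbits in $X$. Each $\Ga$-orbit in $\mathcal C_0$ is closed and countable, hence discrete. Fix a norm on matrices.

A nonzero derivation is unbounded on every interval. The main point of this section is that it is nevertheless locally bounded on closed planes.

\begin{prop}\label{max}
The function $J\mapsto\|\partial J\|$ is bounded on bounded subsets of $\mathcal C_0$.
\end{prop}

\begin{proof}
It suffices to treat $\mathcal C_0\cap\KK$, where $\KK=\hat\Omega\cdot J_0$ and $\hat\Omega\subset G$ is any compact set whose interior projects onto a set containing $\Omega$.

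Let $J\in\KK$, and let $E\perp J$ have norm $1$. Write $J=g\cdot J_0$ and $E=g\cdot E_0$, with $E_0$ real symmetric. The upper left entry of $(u_sa_r)^{-1}\cdot E_0$ is $w(s)/r$ for a nonzero polynomial $w$. Apply Lemma \ref{steer} with an interval on which $|w|$ is bounded below. We find $\gamma\in\Ga$ such that $g'=\gamma gu_sa_r$ is in the interior of $\hat\Omega$, with $|w(s)|/r$ as large as we like. Then $\gamma\cdot J=g'\cdot J_0$ is in the interior of $\KK$, and we can arrange that $\gamma\cdot E=g'(u_sa_r)^{-1}\cdot E_0$ has norm greater than $2$.

These conditions are open in $(J,E)$. By compactness there is a finite set $\Phi\subset\Ga$ such that, for all $J\in\KK$ and $E\perp J$, some $\gamma\in\Phi$ satisfies
$$\gamma\cdot J\in\KK,\qquad\|\gamma\cdot E\|\ge2\|E\|.$$

An orbit in $\mathcal C_0$ has finitely many points in $\KK$. Let $J$ be one of them at which $\|\partial J\|$ is largest. Differentiating $\det J=-1$ shows that $\partial J\perp J$, so we can choose $\gamma\in\Phi$ as above for $E=\partial J$. Now
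$$\partial(\gamma\cdot J)=\gamma\cdot\partial J+(\partial\gamma)J\gamma^*+\gamma J(\partial\gamma)^*.$$
The sum of the last two terms is bounded by a constant $C$ depending only on $\Phi$, $\KK$ and $\partial$. By maximality, $\|\partial J\|\ge2\|\partial J\|-C$. So $\|\partial J\|\le C$, and $C$ does not depend on the orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
By Theorem \ref{affine}, each closed plane comes from a closed $H$-orbit. By the same theorem, $\mathcal C_0$ is dense in $\mathcal C$ if there are infinitely many. Let $\gamma\in\Ga$ be loxodromic. Conjugate $\Ga$ so that $\gamma={\rm diag}(\mu,\mu^{-1})$ with $|\mu|>1$, and put $\kappa=\partial\mu/\mu$.

\medskip

\noindent{\bf Rotation angles:} We show that $\kappa$ is real. The upper right entry of $\gamma^n\cdot J$ is $(\mu/\bar\mu)^nJ_{12}$, and its derivative has modulus
$$|n(\kappa-\bar\kappa)J_{12}+\partial J_{12}|.$$
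The matrices $\gamma^n\cdot J_0$ form a bounded set. For each $n$, choose $J\in\mathcal C_0$ so close to $J_0$ that $|J_{12}|\ge1/2$ and both $J$ and $\gamma^n\cdot J$ are within distance $1$ of that set. Proposition \ref{max} then bounds $n|\kappa-\bar\kappa|$ independently of $n$. So $\kappa\in\R$.

The trace $t=\mu+\mu^{-1}$ satisfies $(\partial t)^2=\kappa^2(t^2-4)$. Therefore
\begin{equation}\label{real}
\im\big((\partial t)^2\,\ol{(t^2-4)}\big)=0.
\end{equation}
This holds for the trace of every element of $\Ga$, being trivial when $t=\pm2$.

\medskip

\noindent{\bf Eigenvalues:} Assume that $\mu^2\notin\R$. We show that $\kappa=0$. If $\gamma'\in\Ga$ has diagonal entries $\alpha,\beta$, then $\gamma^n\gamma'$ has trace $t_n=\alpha\mu^n+\beta\mu^{-n}$, and
$$\partial t_n=n\kappa(\alpha\mu^n-\beta\mu^{-n})+\mu^n\partial\alpha+\mu^{-n}\partial\beta.$$
Substitute this in \eqref{real}. The sequences $n^j\lambda^n$, for distinct pairs $(j,\lambda)$ with $\lambda\neq0$, are linearly independent. So the terms with a factor $n^2$ add up to zero. Since $(\alpha\mu^n-\beta\mu^{-n})^2=(t_n^2-4)+4(1-\alpha\beta)$, this says that
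$$\kappa^2\,\im\big((1-\alpha\beta)\,\ol{(t_n^2-4)}\big)=0\quad\text{for all }n.$$
By Zariski density we can choose $\gamma'$ with $\alpha\beta\ne0,1$. If $\kappa\ne0$, the ratios $(t_{n+1}^2-4)/(t_n^2-4)$ are real. They tend to $\mu^2$, a contradiction. Hence $\partial\mu=0$ for every $\partial$. We conclude that an element of $\Ga$ whose squared trace is not real has algebraic eigenvalues.

\medskip

\noindent{\bf All traces:} By Zariski density, we may take $\gamma$ with non-real squared trace. Let $\gamma'\in\Ga$ be arbitrary. If $\alpha\ne0$, then $t_{n+1}^2/t_n^2\to\mu^2\notin\R$, so $t_n$ is algebraic for infinitely many $n$. If $\beta\neq0$, the same follows on letting $n\to-\infty$. As $\mu$ is algebraic, two such values of $n$ show that $\alpha$ and $\beta$ are algebraic. So in all cases the trace $\alpha+\beta$ of $\gamma'$ is algebraic.

Finally, a non-elementary group with algebraic traces is conjugate into $\PSL_2(\ol{\mathbb Q})$, which has only countably many finitely generated subgroups.
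\end{proof}

\section{Exiting geodesics: an extension and a counterexample}\label{examples}

In this section $\Ga$ is the fiber subgroup of a torsion-free cocompact lattice $\Ga_0$, so that $\Ga_0/\Ga\cong\mathbb Z$. A generator $\phi$ of the deck group acts on $X$ and commutes with $G$.

\subsection{Slowly exiting geodesics}

\begin{proof}[Proof of Theorem \ref{exit}(1)]
Choose a compact set $Q\supset\Omega$ whose translates $\phi^kQ$ cover $X$. Apply Lemma \ref{steer} to $\phi Q\cup\phi^{-1}Q$. It gives $\eta_1>0$ such that any frame of $\phi^kQ$ can be moved into whichever of $\phi^{k\pm1}\Omega$ we choose, by some $u_sa_r$ with $0<s<1/2$ and $\eta_1\le r\le1/2$. These affine maps send $[0,1]$ into itself.

Fix open intervals $I_1,I_2,I_3\subset[-1,1]$ with disjoint closures. Given $x'\in\phi^kQ$, first move it into $\phi^k\Omega$ by an element of $B$ sending $[0,1]$ into $I_j$, and then take $|k|$ steps as above. We get $x'u_sa_r\in\Omega$ with $s\in I_j$ and $\eta_2\eta_1^{|k|}\le r\le1$, for a constant $\eta_2>0$.

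The number $|k|$ is at most an affine function of the distance in $M$ to a fixed point. So if $\epsilon$ is small and $x$ satisfies the hypothesis, there are $R_n\to\infty$ and, for $j=1,2,3$, numbers
$$t_n^j\in R_nI_j,\qquad R_n^{9/10}\le r_n^j\le R_n\qquad\text{with}\qquad xu_{t_n^j}a_{r_n^j}\in\Omega.$$
Suppose that $xU$ is not dense. By Theorem \ref{arcs}, along a subsequence, $x\in Y_j\exp(iw_n^j)$, where $Y_j$ is a closed $H$-orbit and $w_n^j$ is uniformly bounded within distance $r_n^j$ of $t_n^j$. Hence $w_n^j=O(R_n^{1/5})$ on $[-2R_n,2R_n]$.

By \eqref{conj}, the frame $xu_{t_n^1}a_{r_n^1}\in\Omega$ lies in $Y_j\exp(i\hat w_n^j)$ for each $j$, where
$$\hat w_n^j=w_n^j(t_n^1+r_n^1\,\cdot\,)/r_n^1$$
has coefficients $O(R_n^{-7/10})$. The set $Y=Y_1\cup Y_2\cup Y_3$ is a closed embedded submanifold of $X$. So $(y,w)\mapsto y\exp(iw)$ is injective for $y$ in a given compact subset of $Y$ and $w$ small. Therefore $w_n^1=w_n^2=w_n^3$ for large $n$.

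This polynomial is bounded at the three points $t_n^j$. By interpolation it is uniformly bounded on $[-R_n,R_n]$, and so it subconverges to a constant $\sigma$. Thus $x\in Y_1v_\sigma$.

It remains to see that $\ol{xU}=Y_1v_\sigma$. By Lemma \ref{return}, applied to $xu_{t_n^1}$ at scale $r_n^1$, and by \eqref{limit}, the set $\ol{xU}$ meets $W$. Now apply Lemma \ref{closed}.
\end{proof}

\subsection{Example: a horocycle with non-homogeneous closure}
We produce returns of a horosphere by means of the Bruhat decomposition, as in \cite{flm}. We then choose a line in the horosphere which passes close to infinitely many of these returns.

\begin{proof}[Proof of Theorem \ref{exit}(2)]
Since $M$ has two ends, it contains an isometrically embedded line. The frames whose geodesics are such lines project to a nonempty compact $A$-invariant subset of $\Ga_0\backslash G$, which contains a forward recurrent point. Conjugating, we may assume that the geodesic of $\Ga e$ is minimizing in $M$, and that $\Ga_0a_R$ accumulates at $\Ga_0e$ as $R\to\infty$. The first condition implies that the horoball $\mathcal H=\{(z,r):r>1\}$ is disjoint from $\Ga o$.

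By Zariski density there is $\gamma\in\Ga$ with nonzero entries whose lower right entry has modulus different from $1$. For $g$ in a small open neighborhood $\mathcal N$ of $e$, write
$$g^{-1}\gamma g=n_{\xi(g)}\begin{pmatrix}\nu(g)^{-1}&0\\ \kappa(g)&\nu(g)\end{pmatrix},$$
where $n_\xi$ is translation by $\xi$. We may assume that $\xi$, $\kappa$ and $\nu$ are bounded, that $\xi$ has a continuous argument $\theta(g)$, and that $|\nu|$ is bounded away from $0$ and $1$. If $g\in\mathcal N\cap\Ga_0a_R$, then $a_Rg^{-1}\gamma ga_R^{-1}\in\Ga$, because $\Ga$ is normal in $\Ga_0$. Hence
\begin{equation}\label{bruhat}
\Ga n_{R\xi(g)}=\Ga\begin{pmatrix}\nu(g)&0\\-\kappa(g)/R&\nu(g)^{-1}\end{pmatrix}.
\end{equation}

By recurrence, every such $g$ is a limit of elements of $\mathcal N\cap\Ga_0a_{R'}$ with $R'\to\infty$. Starting from $g_1=e$ and $R_1=1$, we can therefore choose $g_k\in\mathcal N\cap\Ga_0a_{R_k}$ with
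$$R_{k+1}\ge2R_k,\qquad|\theta(g_{k+1})-\theta(g_k)|\le1/R_k.$$
The limit $\theta$ of the $\theta(g_k)$ satisfies $|\theta-\theta(g_k)|\le2/R_k$. So the points $R_k\xi(g_k)$ stay at bounded distance from the line $e^{i\theta}\R$.

Let $m$ be the rotation $\zeta\mapsto e^{i\theta}\zeta$, and put $x=\Ga m$. Its ray is minimizing, and $xu_s=\Ga n_{se^{i\theta}}m$. By \eqref{bruhat}, $\ol{xU}$ contains a frame $\Ga p$, where $p$ is an affine map of $\C$ which is not a Euclidean isometry.

Suppose that $\ol{xU}=xL$ for a closed connected subgroup $L\supset U$. If $L$ consists of Euclidean isometries of $\C$, then $\Ga p\in xL$ shows that $\Ga$ contains an affine map which is not an isometry. This map or its inverse sends $o$ into $\mathcal H$, which is impossible.

Otherwise $L$ contains an affine contraction $p'$. Indeed, if $L$ is solvable then it fixes a point of the sphere, necessarily $\infty$. If it is not solvable, it is $G$ or a conjugate of $H$ whose circle passes through $\infty$. Now the set $\{\Ga g:g\mathcal H\cap\Ga o=\emptyset\}$ is closed, is $U$-invariant and contains $x$. So it contains $xp'$. But $o\in mp'\mathcal H$, a contradiction.
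\end{proof}

\end{document}
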